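\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\torus{{\mathbb T}}
\def\heis{{\mathbb H}}
\def\integers{{\mathbb Z}}
\def\expect{{\mathbb E}}
\def\eps{\varepsilon}
\def\bp{{\mathbf p}}
\def\bff{{\mathbf f}}
\def\bg{{\mathbf g}}
\def\bh{{\mathbf h}}
\def\bx{{\mathbf x}}
\def\bF{{\mathbf F}}
\def\bGamma{{\boldsymbol\Gamma}}
\def\bestA{{\mathbf A}_{\mathbf p}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\T{{\mathcal T}}
\def\K{{\mathcal K}}
\def\E{{\mathcal E}}
\def\one{{\mathbf 1}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\tr{\operatorname{tr}}
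\def\Scal{\operatorname{Scal}}
\def\Re{\operatorname{Re}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abr}[1]{\langle #1\rangle}

\begin{document}

\title[Young's inequality for solvable Lie groups]
{On Young's convolution inequality \\ for solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simply connected solvable Lie group, Young's convolution inequality has the same optimal constant as for Euclidean space of equal dimension. We determine, up to constant factors, the amount by which any triple of complex-valued functions falls short of this constant. It is the infimum, over all Gaussian triples built from left-invariant metrics, of a squared distance plus a curvature. The factors depend only on the dimension and the exponents, and all non-endpoint exponents are allowed. In particular, extremizers exist precisely when the group has a flat left-invariant metric. For Heisenberg groups this strengthens theorems of Christ and of O'Neill.

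The analysis rests on a description, with linear error bounds, of the approximately multiplicative sections of a group extension.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the order of magnitude of the deficit in Young's convolution inequality for every simply connected solvable Lie group. We first recall what is known for Euclidean and Heisenberg groups, and then state the inequality for solvable groups. To each left-invariant metric and each left-invariant one-form $\xi$ we attach a triple of Gaussians. The main theorem says that the deficit has exactly three sources: the distance to such a triple, the scalar curvature of the metric, and $d\xi$.

The proof is an induction on the dimension, in which each step loses only a constant factor. It combines the Euclidean theory in dimensions one and two with the geometry of nearly flat solvable groups and with two approximate functional equations.

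\subsection{Young's inequality for Euclidean groups}

We call $\bp=(p_1,p_2,p_3)$ \emph{admissible} if $p_j\in(1,\infty)$ and $\sum_j p_j^{-1}=2$. Let $q_j$ be the exponent conjugate to $p_j$, so that $\sum_j q_j^{-1}=1$, and let $\bestA=\prod_j p_j^{1/2p_j}q_j^{-1/2q_j}$. Beckner \cite{beckner} and Brascamp and Lieb \cite{BL} proved that
\begin{equation}\label{eq:euclid}
\Big|\iint_{\reals^n\times\reals^n} f_1(x)f_2(y)f_3(-x-y)\,dx\,dy\Big|\le \bestA^n\prod_j\norm{f_j}_{p_j}.
\end{equation}
The nonnegative extremizing triples are those of the form $c_je^{-q_jQ(x-b_j)}$, with $Q$ a positive definite quadratic form and $b_1+b_2+b_3=0$.

Christ \cite{christyoungest} showed that near-extremizers are close in norm to extremizers, and later obtained a square root rate when all $p_j\le 2$ \cite{christsharpened}. For nonnegative functions and all exponents, Ammari \cite{ammari} has recently shown that the deficit controls the squared Hellinger distance to the extremizers. His theorem covers all extremizable Brascamp--Lieb data.

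\subsection{Young's inequality for Heisenberg groups}

The group $\heis^d$ is $\reals^{2d}\times\reals$ with the product $(x,t)(x',t')=(x+x',t+t'+\omega(x,x'))$, where $\omega$ is the standard symplectic form. Its optimal constant is $\bestA^{2d+1}$, and is not attained \cite{kleinrusso},\cite{beckner1995}. Following Christ \cite{christheis}, up to an immaterial normalization, call a triple \emph{$\bp$--compatible and $\eps$--diffuse} if it is obtained from
\begin{equation}\label{eq:diffuse}
e^{-q_j(|Lx|^2+at^2)+ibt},\qquad \max(a^{1/2},a,|b|)\,\norm{L^{-1}}^2\le\eps,
\end{equation}
by symmetries of the inequality. These are generated by translations, dilations, symplectic maps, shears $t\mapsto t+\varphi(x)$, modulations in $x$, and complex scalar factors.

The main theorem of \cite{christheis} asserts that a triple which attains the optimal constant up to a factor $1-\delta$ is within $\eps(\delta)$, in the $L^{p_j}$ norms, of a compatible $\eps(\delta)$--diffuse triple. Here $\eps(\delta)\to0$ at an unspecified rate. O'Neill \cite{oneill} proved that one may take $\eps(\delta)=C\delta^{1/2}$ when $\bp\in(1,2)^3$, locally uniformly in $\bp$. He also gave variants, modeled on those of \cite{christsharpened}, in which some $p_j\ge2$. His proof expands the functional about the abelian group law. An analogue of the qualitative theorem for the $ax+b$ group, due to Scerbo, is reported in \cite{christheis}.

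\subsection{Young's inequality for solvable groups}

Throughout, $G$ is a connected, simply connected solvable Lie group of dimension $n\ge1$, with Lie algebra $\fg$, identity element $1$ and \emph{right} Haar measure $dx$. Set $\Delta=\det\Ad$, so that $d(ux)=\Delta(u)\,dx$ and $d(x^{-1})=\Delta(x)^{-1}dx$. Indices $j\in\{1,2,3\}$ are read modulo $3$. Any two of the three variables are coordinates on
\[\Lambda=\Lambda_G=\{\bx\in G^3: x_1x_2x_3=1\}.\]
Let $d\lambda_j=dx_{j+1}\,dx_{j+2}$, and let $\lambda=\prod_j\lambda_j^{1/q_j}$ be the geometric mean of these three measures. Explicitly, $d\lambda=\Delta(x_3)^{1/q_1}\Delta(x_2)^{-1/q_2}dx_1\,dx_2$. Define
\[\T_G(\bff)=\int_\Lambda \prod_j f_j(x_j)\,d\lambda(\bx).\]
This is the usual modularly weighted convolution form, written so as to be invariant under cyclic permutation of the indices. Nielsen \cite{nielsen} proved that
\begin{equation}\label{eq:young}
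|\T_G(\bff)|\le\bestA^n\prod_j\norm{f_j}_{p_j},
\end{equation}
with optimal constant. Wu and Yang \cite{wuyang} have now found the optimal constant for all second countable locally compact groups.

Our theorem goes beyond \cite{christheis} and \cite{oneill} in three respects. It applies to all simply connected solvable groups, with constants independent of the group. It gives the optimal rate for all three functions and all admissible exponents. Finally, it is two-sided. This last feature requires a distance that is strictly stronger than the $L^p$ distance when $p<2$, so the conclusion is stronger even for $\heis^d$ and $\bp\in(1,2)^3$. We do not track the dependence of the constants on $\bp$.

\section{Definitions and main theorem}

Constants $c,C$, and those implicit in the symbols $O$ and $\asymp$, depend only on $n$ and $\bp$ unless otherwise indicated.

\subsection{Deficit and distance}
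A triple $\bff$ is \emph{normalized} if $\norm{f_j}_{p_j}=1$ for each $j$. Its \emph{deficit} is then
\[\delta(\bff)=\delta_G(\bff)=1-\bestA^{-n}|\T_G(\bff)|.\]
For unit vectors $f,g\in L^p$, and for normalized triples, define
\[D_p(f,g)=\big\|\,|f|^{\frac p2-1}f-|g|^{\frac p2-1}g\,\big\|_{L^2},\qquad D(\bff,\bg)^2=\sum_jD_{p_j}(f_j,g_j)^2.\]
The metric $D_p$ is bounded by $2$. For nonnegative functions it is the Hellinger distance between $f^p$ and $g^p$. We will see in \S\ref{sec:suff} that
\begin{equation}\label{eq:DtoLp}
\norm{f-g}_p^{\max(2,p)}\le C D_p(f,g)^2.
\end{equation}
Rescaling Haar measure, and renormalizing the functions accordingly, affects neither $\delta$ nor $D$.

\subsection{Symmetries}
Given $u_1,u_2,u_3\in G$, the associated \emph{translation} replaces $f_j(x)$ by $\Delta(u_j)^{1/p_j}f_j(u_jxu_{j+1}^{-1})$. It preserves the norms and $\T_G$. A \emph{symmetry} is a translation followed by multiplication of each $f_j$ by a constant of modulus one. Symmetries preserve $\delta$ and $D$.

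\subsection{Gaussian triples}
An inner product on $\fg$ determines a left-invariant Riemannian metric on $G$, whose scalar curvature is a constant $\Scal$. Write $|x|$ for the distance from $1$ to $x$, and $B_r=\{|x|\le r\}$. An element $\xi\in\fg^*$ is a left-invariant one-form, with $d\xi(X,Y)=-\xi([X,Y])$. Tensors are measured in the Hilbert--Schmidt norm.

\begin{definition}
The \emph{canonical Gaussian triple} associated to an inner product on $\fg$ and to $\xi\in\fg^*$ is
\[g_j(x)=c_j\exp\Big(-q_j|x|^2+i\int_1^x\xi\Big).\]
The integral is taken along the minimizing geodesic, which is unique for almost every $x$, and $c_j>0$ is the normalizing constant. A \emph{Gaussian triple} $\bg$ is the image of a canonical one under a symmetry. We regard the inner product and $\xi$ as part of its data, and define its \emph{curvature} to be
\[\K(\bg)=|\Scal|+|d\xi|^2.\]
\end{definition}

\subsection{Main theorem}

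\begin{theorem}\label{thm:main}
For each $n\ge1$ and each admissible $\bp$ there exists $C<\infty$ such that the following hold for every connected, simply connected solvable Lie group $G$ of dimension $n$ and every normalized triple $\bff$ of complex-valued functions on $G$.
\begin{enumerate}
\item[(a)] There exists a Gaussian triple $\bg$ satisfying $D(\bff,\bg)^2+\K(\bg)\le C\delta(\bff)$.
\item[(b)] Every Gaussian triple $\bg$ satisfies $\delta(\bff)\le C\big(D(\bff,\bg)^2+\K(\bg)\big)$.
\end{enumerate}
Thus
\[\delta(\bff)\asymp\inf_{\bg}\big(D(\bff,\bg)^2+\K(\bg)\big).\]
\end{theorem}

\begin{corollary}\label{cor:flat}
Extremizers of \eqref{eq:young} exist if and only if $G$ has a flat left-invariant metric. The normalized extremizers are exactly the Gaussian triples for which the metric is flat and $d\xi=0$.
\end{corollary}

For example, the universal cover $\complex\rtimes\reals$ of the group of motions of the plane has extremizers. It has flat metrics in which the Lie bracket is arbitrarily large. So near-extremizers need not live at a scale at which the group is nearly abelian. For nilpotent groups they must.

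\begin{corollary}\label{cor:nilpotent}
Let $G$ be nilpotent. Theorem~\ref{thm:main} remains true if the canonical Gaussians are replaced by
\[g_j(\exp X)=c_je^{-q_j|X|^2+i\xi(X)}\]
and $|\Scal|$ is replaced by the squared norm of the Lie bracket. The triple in {\rm(a)} satisfies $\norm{f_j-g_j}_{p_j}\le C\delta(\bff)^{1/\max(2,p_j)}$. For no $G$, $\bp$ or $j$ can this power of $\delta$ be increased.
\end{corollary}

\begin{corollary}\label{cor:heis}
Let $\bp$ be admissible and let $0\ne f_j\in L^{p_j}(\heis^d)$ satisfy $|\T_{\heis^d}(\bff)|\ge(1-\delta)\bestA^{2d+1}\prod_j\norm{f_j}_{p_j}$. Then there is a $\bp$--compatible $C\delta^{1/2}$--diffuse triple $\bg$ such that
\[\norm{f_j-g_j}_{p_j}\le C\delta^{1/\max(2,p_j)}\norm{f_j}_{p_j}\quad\text{for } j\in\{1,2,3\}.\]
\end{corollary}

The plan of slicing along a normal subgroup and studying functional equations for the parameters of the slices is taken from \cite{christheis}. The new work lies in carrying it out with no loss in the power of $\delta$, over a nonabelian base whose bracket may be large. Estimates that bound both the distance to a family of profiles and the deficit of the profile were formulated by Ammari and Figalli \cite{AF}, who proved them for Euclidean Brascamp--Lieb data. The obstruction that leads to the power $\max(2,p_j)$ is known in the Euclidean setting; see Bennett and Christ \cite{BC}.

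\section{Nearly flat metrics}\label{sec:geometry}

Fix a chain of ideals $0=\fg_0\subset\fg_1\subset\dots\subset\fg_m=\fg$ that admits no refinement. By Lie's theorem each $\fg_k/\fg_{k-1}$ is abelian, has dimension $1$ or $2$, and is annihilated by $[\fg,\fg]$.

The group $V=\exp\fg_1$ is a closed normal vector subgroup. We identify it with $\fg_1$, and for $v\in V$ the symbol $|v|$ always means the Euclidean norm. The quotient $H=G/V$ is simply connected and solvable, and its Lie algebra $\fh$ inherits a chain. Let $\pi:G\to H$ be the projection. For $h=\pi(x)$ and $v\in V$ write $A_hv=xvx^{-1}$.

\subsection{Torsion and scalar curvature}
Let an inner product on $\fg$ be given, and let $V_k=\fg_k\cap\fg_{k-1}^\perp$. Let $\ell:\fh\to V^\perp$ be the inverse of $d\pi|_{V^\perp}$, and give $\fh$ the inner product that makes $\ell$ an isometry. For $X,Y\in\fh$ set
\begin{equation}\label{eq:OmegaS}
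\Omega(X,Y)=[\ell X,\ell Y]-\ell[X,Y],\qquad S(X)=\text{the symmetric part of } dA(X).
\end{equation}
Differentiating $|A_h^{-1}v|^2$ along a geodesic gives
\begin{equation}\label{eq:Anorm}
e^{-|S||h|}|v|\le|A_hv|\le e^{|S||h|}|v|.
\end{equation}

For $X\in\fg$ let $R_k(X)$ be the skew part of the map induced by $\ad X$ on $\fg_k/\fg_{k-1}\cong V_k$, and let $R=\bigoplus_kR_k$. Each $R_k$ vanishes on $\fg_k+[\fg,\fg]$, and has commuting values because $\dim V_k\le2$. So $R$ is the differential of a homomorphism $\rho:G\to SO(\fg)$ whose values preserve each $V_k$. Define
\[\tau(X,Y)=[X,Y]-R(X)Y+R(Y)X,\qquad \eps=\eps_G=|\tau|.\]
One can always make $\eps$ small by multiplying the inner product by a large constant. No bound on $R$ will ever be assumed.

\begin{lemma}\label{lemma:scal}
One has $-\Scal\asymp\eps^2$, $|\log\Delta(x)|\le C\eps|x|$, and
\begin{equation}\label{eq:epsrec}
\eps_G^2=\eps_H^2+|\Omega|^2+2|S|^2.
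\end{equation}
\end{lemma}

\begin{proof}
For $X,Y\in\fh$ and $v,v'\in V$ we have $\tau(\ell X,\ell Y)=\ell\tau_H(X,Y)+\Omega(X,Y)$, $\tau(\ell X,v)=S(X)v$ and $\tau(v,v')=0$. This gives \eqref{eq:epsrec}. Since $\tr\ad(\ell X)=\tr\ad X+\tr S(X)$ and $\tr\ad v=0$, induction gives $|\tr\circ\ad|\le C\eps$. The bound for $\Delta$ follows.

In an orthonormal basis $(e_a)$, one has \cite[Corollary 7.39]{besse}
\[-\Scal=\Sigma_G+|\tr\circ\ad|^2,\qquad \Sigma_G=\tfrac14\sum_{a,b}|[e_a,e_b]|^2+\tfrac12\sum_a\tr\big((\ad e_a)^2\big).\]
Take a basis adapted to $V\oplus V^\perp$. Since $(\ad v)^2=0$ and $|dA(X)|^2+\tr(dA(X)^2)=2|S(X)|^2$, we find that $\Sigma_G=\Sigma_H+\frac14|\Omega|^2+|S|^2$. By induction, $\frac14\eps^2\le\Sigma_G\le\frac12\eps^2$.
\end{proof}

\subsection{Coordinates}
For $v=\sum v_k$ with $v_k\in V_k$ let $E(v)=\exp v_1\cdots\exp v_m$. By induction, $E$ is a diffeomorphism of $\fg$ onto $G$ that carries Lebesgue measure to a right Haar measure. Indeed, $\sigma=E\circ\ell\circ E_H^{-1}$ is a smooth section of $\pi$, one has $E(v_1+\ell w)=v_1\sigma(E_H(w))$, and $dv\,dh$ is right-invariant in the coordinates $x=v\sigma(h)$.

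Set $\Phi=E^{-1}$. Whenever an inner product has been chosen, we normalize $dx$ to be Lebesgue measure in these coordinates. For all $x$,
\begin{equation}\label{eq:global}
|x|\le\sqrt n\,|\Phi(x)|.
\end{equation}
Tangent spaces are identified with $\fg$ by left translation. A path is \emph{horizontal} if its velocity lies in $\ell(\fh)$. Write $\Lambda(r)=\Lambda\cap B_r^3$ and $\abr{\bx}=1+\max_j|x_j|$.

\begin{lemma}\label{lemma:coords}
Let $\eps r\le c$ and $x,y\in B_r$. Then $|\Phi(x)|\le 2|x|$, and the following hold.
\begin{enumerate}
\item[(i)] $d\Phi_x=\rho(x)+O(\eps r)$.
\item[(ii)] $|\Phi(x)|=|x|+O(\eps r^2)$ and $\Phi(xy)=\Phi(x)+\rho(x)\Phi(y)+O(\eps r^2)$.
\item[(iii)] If $v\sigma(h)$ is joined to $1$ by a horizontal path of length at most $r$, then $|v|\le C\eps r^2$.
\item[(iv)] If $\bh\in\Lambda_H(r)$, then $z=\sigma(h_1)\sigma(h_2)\sigma(h_3)\in V$ satisfies $|z|\le C\eps r^2$.
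\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[dE_v(w)=\sum_k e^{-\ad v_m}\cdots e^{-\ad v_{k+1}}\int_0^1e^{-t\ad v_k}w_k\,dt.\]
If $l\ge k$ and $Y\in\fg_k$ then $R(Y)v_l=0$. So $\ad v_l=R(v_l)+\tau(v_l,\cdot)$ on $\fg_k$, a subspace preserved by $\ad v_l$ and by $R(v_l)$. Because $R(v_l)$ is skew, Duhamel's formula gives $e^{-t\ad v_l}=e^{-tR(v_l)}+O(\eps|v|)$ on $\fg_k$, for $0\le t\le1$ and $\eps|v|\le1$. Moreover $R(v_l)w_k=0$ for $l\le k$. Hence
\[dE_v=\rho(E(v))^{-1}+O(\eps|v|).\]
Consequently $d\Phi=\rho+O(\eps|\Phi|)$ has operator norm at most $2$ where $\eps|\Phi|$ is small. A path of length $r\le c/\eps$ from $1$ therefore stays in $\{|\Phi|\le2r\}$. This proves the first assertion and (i).

For the first part of (ii), compare lengths along a minimizing geodesic and along $t\mapsto E(t\Phi(x))$. For the second, let $w=\Phi(y)$ and integrate
\[\tfrac{d}{dt}\Phi(xE(tw))=\rho(xE(tw))\rho(E(tw))^{-1}w+O(\eps r^2)=\rho(x)w+O(\eps r^2).\]
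The $V$--component of $\Phi(v\sigma(h))$ is $v$, and $\rho$ preserves $V^\perp$. So (iii) follows from (i). Likewise (iv) follows from (ii), since $|\sigma(h_j)|\le2\sqrt n\,r$.
\end{proof}

\subsection{Gaussians in coordinates}
For $\xi\in\fg^*$ let $\eps_\xi=(\eps^2+|d\xi|^2)^{1/2}$. By Lemma~\ref{lemma:scal}, $\eps_\xi^2\asymp\K$. Consider the group $\reals\times G$, with first ideal $\reals$ and with $|(t,X)|^2=(t-\xi(X))^2+|X|^2$. For this group
\[\ell X=(\xi(X),X),\quad \Omega=d\xi,\quad S=0,\quad \sigma(x)=(\xi(\Phi(x)),x),\]
and $\eps_{\reals\times G}=\eps_\xi$. Thus (iii) and (iv) give
\begin{align}
\Big|\int_\gamma\xi-\xi(\Phi(x))\Big|&\le C\eps_\xi r^2,\label{eq:phase1}\\
\big|e^{i\sum_j\xi(\Phi(x_j))}-1\big|&\le C\eps_\xi\abr{\bx}^2.\label{eq:phase2}
\end{align}
In \eqref{eq:phase1}, $\gamma$ is any path from $1$ to $x$ of length at most $r\le c/\eps_\xi$. Inequality \eqref{eq:phase2} holds for all $\bx\in\Lambda$, being trivial when $\eps_\xi\abr{\bx}>c$.

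Define normalized triples $\bGamma=\bGamma^G$ and $\bGamma_\xi$ by
\[\Gamma_j=c_je^{-q_j|\Phi|^2},\qquad \Gamma_{\xi,j}=e^{i\xi\circ\Phi}\Gamma_j.\]
Note that $\Gamma^G_j(v\sigma(h))=\Gamma_j^V(v)\Gamma^H_j(h)$.

\begin{lemma}\label{lemma:compare}
The canonical Gaussian triple satisfies $D(\bg,\bGamma_\xi)\le C\eps_\xi$.
\end{lemma}

\begin{proof}
We may assume that $\eps_\xi$ is small. The balls $B_r$ are symmetric, so their left and right Haar measures agree, and these are comparable to $1$ for $\frac12\le r\le3$. Hence $B_2$ is covered by $C$ left translates of $B_1$. Since $B_{k+1}=B_2B_{k-1}$, the measure of $B_k$ is at most $C^k$.

Omit the constants $c_j$ and apply $f\mapsto|f|^{p_j/2-1}f$ to both functions. The results differ pointwise by at most $C\eps_\xi(1+|x|)^3e^{-c|x|^2}$. This follows from (ii) and \eqref{eq:phase1} if $\eps_\xi|x|^3\le1$, and from \eqref{eq:global} otherwise. So they differ by $O(\eps_\xi)$ in $L^2$. One of them has a fixed positive norm, so the bound survives normalization.
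\end{proof}

It therefore suffices to prove Theorem~\ref{thm:main} with $\bGamma_\xi$ in place of the canonical triple and $\eps_\xi^2$ in place of $\K$.

\section{Approximate solutions of functional equations}\label{sec:FE}

In this section $H$ is any simply connected solvable group of dimension at most $n$, equipped with a chain of ideals and an inner product. A radius $r\ge2$ is given. Constants may depend on $r$. The quantities $\eps_H$, $\eta\ge0$ and $\kappa>0$ are assumed to be smaller than such a constant.

As in \cite{christheis}, ``nearly all'' means outside a set whose measure tends to $0$ with $\kappa$, at a rate depending only on $n,\bp,r$. On all balls that occur, $\Delta\asymp1$. So translations and inversion distort measure by bounded factors, and $d\lambda\asymp dh_i\,dh_j$ for $i\ne j$. These balls have measure comparable to $1$.

By taking a bump function of $\Phi$ we obtain a smooth $\psi\ge0$, supported in $B_1$, with $\int\psi=1$ and $\psi+|d\psi|\le C$. Second derivatives of $\psi$ along invariant vector fields are not uniformly bounded, since the bracket may be large. The estimates below use only first derivatives.

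\subsection{Quadratic forms}
For positive definite forms let $\operatorname{dist}(Q,Q')=\sup_{v\neq0}|\log (Q(v)/Q'(v))|$. Write $Q\approx Q'$ if this is at most $C\eta$. The relation is preserved by composition with any invertible linear map.

\begin{lemma}\label{lemma:forms}
Let $A$ be a representation of $H$ on a real vector space $V$ of dimension at most $2$. Let $Q_{j,h}$ be positive definite forms on $V$, Borel in $h$, such that
\begin{equation}\label{eq:FEforms}
Q_{j,h_j}\circ A_{h_j}\approx Q_{j+1,h_{j+1}}\quad\text{for } j\in\{1,2,3\}
\end{equation}
for all $\bh\in\Lambda_H(2r)$ outside a set of measure $\kappa$. Then there is a positive definite form $Q$ such that $Q_{j,h}\approx Q$ for each $j$ and nearly all $h\in B_r$. With respect to $Q$, the symmetric part $S$ of $dA$ satisfies $|S|\le C\eta$.
\end{lemma}

\begin{proof}
For each $j$, \eqref{eq:FEforms} holds for nearly all $(h_j,h_{j+1})\in B_r^2$. By Fubini's theorem there are forms $Q_j$ such that $Q_{j,h}\circ A_h\approx Q_{j+1}\approx Q_{j+1,h}$ for nearly all $h\in B_r$. Hence $Q_j\circ A_h\approx Q_{j+1}$ for nearly all $h\in B_2$.

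Given any $k\in B_1$, choose $h\in B_1$ such that this holds at both $h$ and $kh$. It follows that $Q_j\circ A_k\approx Q_j$ for every $k\in B_1$, and then that $Q_1\approx Q_2\approx Q_3$. Set $Q=\int Q_1\circ A_k\,\psi(k)\,dk$. Then $Q\approx Q_1$, and by right invariance
\[Q\circ A_h=Q_1+\int(Q_1\circ A_k-Q_1)\,\psi(kh^{-1})\,dk.\]
Differentiation at $h=1$ gives $|Q(S(X)v,v)|\le C\eta|X|Q(v)$.
\end{proof}

\subsection{Sections}
Let $\pi:\tilde H\to H$ be a surjective homomorphism of connected Lie groups. Assume that its kernel $V$ is either a Euclidean space of dimension at most $2$, or $\torus=\reals/2\pi\integers$. Write $|v|$ for the distance to $0$ in $V$. Assume that the conjugation action satisfies $|A_hv|\le2|v|$ for $h\in B_1$.

For $x,y\in\tilde H$ write $x\approx y$ if $\pi(x)=\pi(y)$ and $|xy^{-1}|\le C\eta$. Among elements lying over a bounded ball, this relation respects products and inverses. For any linear right inverse $\ell$ of $d\pi$, define $\Omega$ by \eqref{eq:OmegaS}, and define a section by $\sigma(E_H(w))=\exp(\ell w_1)\exp(\ell w_2)\cdots$.

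\begin{proposition}\label{prop:sections}
Let $s_1,s_2,s_3$ be Borel sections of $\pi$ such that
\begin{equation}\label{eq:FEsections}
s_1(h_1)s_2(h_2)s_3(h_3)\approx1
\end{equation}
for all $\bh\in\Lambda_H(50nr)$ outside a set of measure $\kappa$. Then there exist a linear right inverse $\ell$ of $d\pi$ with $|\Omega|\le C\eta$, and $u_1,u_2,u_3\in V$, such that
\[s_j(h)\approx u_j\sigma(h)u_{j+1}^{-1}\quad\text{for each $j$ and nearly all } h\in B_r.\]
\end{proposition}

The first step of the proof is a majority argument of the kind used in \cite{BLR}. The second is a quantitative form of van Est's passage from group cocycles to Lie algebra cocycles \cite{vanest}.

\begin{proof}
A measurable family of diameter $O(\eta)$ in a fiber of $\pi$ has a well-defined mean with respect to any probability measure. Means commute with products and inverses, because $(vx)(v'y)=(v+A_{\pi x}v')xy$ is affine in $(v,v')$. Let $L=6nr$. We may take the exceptional set to be Borel.

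\emph{Step 1: Removal of the exceptional set.}
Fix $h\in B_{4L}$. For nearly all $(a,b)\in B_1\times B_{3L}$, uniformly in $h$, neither $(ah,b,(ahb)^{-1})$ nor $(a,hb,(ahb)^{-1})$ is exceptional. For such pairs,
\[s_1(a)^{-1}s_1(ah)\approx s_2(hb)s_2(b)^{-1}.\]
Call $b$ good for $h$ if $(a,b)$ is such a pair for more than half of all $a\in B_1$. Nearly every $b$ is good. Any two good elements share a partner $a$, so the corresponding values of $s_2(hb)s_2(b)^{-1}$ are within $O(\eta)$ of each other. Let $t(h)$ be the mean of these values. Then $t$ is a Borel section, and for every $h\in B_{4L}$,
\begin{equation}\label{eq:tprops}
s_2(hb)\approx t(h)s_2(b),\qquad s_1(ah)\approx s_1(a)t(h)
\end{equation}
for all good $b$ and nearly all $a\in B_1$.

Given $h,k\in B_{2L}$, choose $b\in B_1$ good for $k$ and for $hk$, with $kb$ good for $h$. Then $t(hk)s_2(b)\approx s_2(hkb)\approx t(h)t(k)s_2(b)$. Thus
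\begin{equation}\label{eq:cocycle}
z(h,k):=t(h)t(k)t(hk)^{-1}=O(\eta)\quad\text{for all } h,k\in B_{2L}.
\end{equation}
Small elements of $V$, such as these, are identified with elements of its Lie algebra.

\emph{Step 2: Smoothing.}
Let $d_lb=d(b^{-1})$ be left Haar measure, and let $\psi_b(h)=\psi(b^{-1}h)$. Let $a,b,b'\in B_1$ be independent random elements with law $\psi_b(1)\,d_lb$. Then $hb$ has law $\psi_b(h)\,d_lb$. For $h\in B_{L+2}$ let $t'(h)$ be the mean of
\[t(a)\,t(a^{-1}hb)\,t(b)^{-1}.\]
By \eqref{eq:cocycle}, $t'\approx t$.

Let $h\in B_{L+1}$ and $k\in B_1$. Compute $t'(h)$, $t'(k)$ and $t'(hk)$ using the pairs $(a,b)$, $(b,b')$ and $(a,b')$, respectively. This shows that $z'(h,k):=t'(h)t'(k)t'(hk)^{-1}$ is the mean of $A_az(a^{-1}hb,b^{-1}kb')$. Therefore
\begin{equation}\label{eq:zprime}
z'(h,k)=\iint W(b,b')\,\psi_b(h)\,\psi_{b'}(hk)\,d_lb\,d_lb',
\end{equation}
where $W(b,b')=O(\eta)$ is the mean over $a$ of $A_az(a^{-1}b,b^{-1}b')$. In particular $z'$ is smooth.

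It follows that $t'$ is smooth in the interior of $B_{L+1}$. Indeed, write $t'=\phi\, s_0$, where $s_0$ is a smooth section and $\phi$ is Borel with values in $V$. Then $\phi(h)=\phi(hk)-A_h\phi(k)+\zeta(h,k)$ with $\zeta$ smooth. The right-hand side, as a function of $k$, depends continuously on $h$ in the topology of convergence in measure. So $\phi$ is continuous. The identity then lifts locally to the Lie algebra of $V$, and integration against a bump function of $k$ shows that $\phi$ is smooth.

Define a one-form $\beta$ on $B_L$ by differentiating \eqref{eq:zprime} in $k$ at $k=1$. Then
\[\beta=\iint W\,\psi_b\,d\psi_{b'}\;d_lb\,d_lb',\qquad d\beta=\iint W\,d\psi_b\wedge d\psi_{b'}\;d_lb\,d_lb',\]
so $|\beta|+|d\beta|\le C\eta$. Since $z'(1,k)=t'(1)$ for all $k$, the form $\beta$ vanishes at $1$, and $t'(1)=O(\eta)$.

Let $t''=t'(1)^{-1}t'$, and let $\ell$ be the differential of $t''$ at $1$. Then $t''\approx t$, $t''(1)=1$, and $t''(h)t''(k)t''(hk)^{-1}=z'(h,k)-A_ht'(1)$. Differentiate this in $k$ at $k=1$. In terms of the left Maurer--Cartan forms $\theta$ of $\tilde H$ and $\theta_H$ of $H$, the result is
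\begin{equation}\label{eq:MC}
(t'')^*\theta=\ell\,\theta_H-A_h^{-1}\beta.
\end{equation}
Take the exterior derivative at $1$, and use $d\theta(X,Y)=-[\theta X,\theta Y]$ and the vanishing of $\beta$ at $1$. This gives $\Omega=d\beta|_{1}$, so $|\Omega|\le C\eta$.

\emph{Step 3: Conclusion.}
Suppose that $v(s)t''(h(s))$ is a horizontal path for $\ell$ that starts at $1$, with $v(s)\in V$. By \eqref{eq:MC}, $\dot v=\beta(\dot h)$. For $h\in B_{3r}$, the point $\sigma(h)$ is the endpoint of the horizontal lift of a path of length at most $\sqrt n\,|\Phi_H(h)|\le L$. Hence $\sigma\approx t$ on $B_{3r}$.

By Fubini's theorem there exist $a,b\in B_1$ for which \eqref{eq:tprops} holds for nearly all $h\in B_{3r}$. Put $u_1=s_1(a)t(a)^{-1}$, $u_2=1$ and $u_3=s_2(b)^{-1}t(b)$. By \eqref{eq:cocycle}, $s_1\approx u_1t$ and $s_2\approx t\,u_3^{-1}$ at nearly all points of $B_{2r}$. Nearly every $h_3\in B_r$ belongs to a nonexceptional triple in which $h_1$ and $h_2$ are such points. Then \eqref{eq:FEsections} and \eqref{eq:cocycle} give $s_3(h_3)\approx u_3t(h_3)u_1^{-1}$.
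\end{proof}

\section{Decomposition of the deficit}\label{sec:slicing}

We review the slicing argument of \cite{kleinrusso} and \cite[\S5]{christheis}, keeping track of the modular factors. Let $V$ and $H=G/V$ be as in \S\ref{sec:geometry}, and let $\bff$ be a normalized triple of nonnegative Borel functions on $G$. Put $F_j(\pi x)=\norm{f_j(\cdot\,x)}_{L^{p_j}(V)}$, so that $\bF$ is a normalized triple on $H$. Write
\[f_j=(F_j\circ\pi)\,\tilde f_j\quad\text{almost everywhere},\]
where $\tilde f_j\ge0$ is Borel and $\norm{\tilde f_j(\cdot\,x)}_{L^{p_j}(V)}=1$ for every $x$. Where $F_j\in\{0,\infty\}$, any such choice will do.

Given $\bh\in\Lambda_H$, choose lifts $x_j\in\pi^{-1}(h_j)$ and let $z=x_1x_2x_3\in V$. Then $(v_1x_1,v_2x_2,v_3x_3)\in\Lambda_G$ if and only if $w_1+w_2+w_3=0$, where
\begin{equation}\label{eq:w}
w_1=v_1+z,\qquad w_2=A_{h_1}v_2,\qquad w_3=A_{h_1h_2}v_3.
\end{equation}
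The \emph{slice} $\bff_\bh$ is the triple on $V$ obtained by normalizing the functions $w_j\mapsto\tilde f_j(v_jx_j)$. A change of lifts changes it by a translation.

Let $J_j$ be the Jacobian of $v_j\mapsto w_j$. The measure $\lambda_j$ for $G$ equals $(J_{j+1}J_{j+2})^{-1}$ times the product of the corresponding measures for $V$ and $H$. Taking the geometric mean, $d\lambda_G=\prod_jJ_j^{-1/p_j}\,d\lambda_V\,d\lambda_H$. The factors $J_j^{-1/p_j}$ are exactly those that normalize the slice. So
\[\T_G(\bff)=\int_{\Lambda_H}\T_V(\bff_\bh)\prod_jF_j(h_j)\,d\lambda_H(\bh).\]
Together with \eqref{eq:euclid}, this proves \eqref{eq:young} by induction. It also gives
\begin{equation}\label{eq:split}
\delta_G(\bff)=\delta_H(\bF)+\bestA^{-\dim H}\int_{\Lambda_H}\delta_V(\bff_\bh)\prod_jF_j(h_j)\,d\lambda_H(\bh).
\end{equation}

When an inner product is given, define measures on $G$ and on $\Lambda_G$ by
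\[d\mu_j=\Gamma_j^{p_j}\,dx,\qquad d\nu=d\nu_G=\bestA^{-n}\prod_j\Gamma_j(x_j)\,d\lambda.\]
By \eqref{eq:young} and \eqref{eq:global}, $\nu$ has mass at most $1$ and
\begin{equation}\label{eq:moments}
\int\abr{\bx}^6\,d\nu\le C.
\end{equation}
If $G=\reals^n$, then $\nu$ is a centered Gaussian probability measure. In each coordinate, the covariance of $x_i$ and $x_j$ is $\frac12(q_i^{-1}\delta_{ij}-q_i^{-1}q_j^{-1})$. So the marginals are the $\mu_j$, and the correlations are
\begin{equation}\label{eq:corr}
r_{ij}=-\sqrt{(p_i-1)(p_j-1)}\in(-1,0)\qquad(i\ne j).
\end{equation}
By Mehler's formula, the law of $(x_i,x_j)$ then has a square integrable density with respect to $\mu_i\times\mu_j$.

\section{Sufficiency}\label{sec:suff}

For $a,b\in\complex$ and $1<p<\infty$,
\begin{equation}\label{eq:pointwise}
\frac{|a|^p}{p}+\frac{|b|^p}{p'}-\Re(a\bar b|b|^{p-2})\asymp\big||a|^{\frac p2-1}a-|b|^{\frac p2-1}b\big|^2\asymp|a-b|^2(|a|+|b|)^{p-2}.
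\end{equation}
Indeed, one may take $b=1$. All three expressions are then continuous, positive for $a\ne1$, comparable to $|a-1|^2$ near $1$, and comparable to $|a|^p$ near infinity.

The second comparison gives \eqref{eq:DtoLp}, directly if $p\ge2$ and by H\"older's inequality if $p<2$. The first gives, for unit vectors $f,k\in L^p$,
\begin{equation}\label{eq:holder}
1-\Re\int f\,\bar k|k|^{p-2}\asymp D_p(f,k)^2.
\end{equation}
This is a complex form of Aldaz's stable H\"older inequality \cite{aldaz}.

Set $\delta^*(\bff)=1-\bestA^{-n}\Re\T_G(\bff)$. Then $\delta\le\delta^*$, with equality if $\T_G(\bff)\ge0$.

\begin{lemma}\label{lemma:lipschitz}
Let $\bff,\bff'$ be normalized, and let $d_j=D_{p_j}(f_j,f_j')$. With constants depending only on $\bp$, and for each $i$,
\begin{align}
\delta^*(\bff)&\le C\big(\delta^*(\bff')+d_1^2+d_2^2+d_3^2\big),\label{eq:lip1}\\
d_i^2&\le C\big(\delta^*(\bff)+\delta^*(\bff')+d_{i+1}^2+d_{i+2}^2\big).\label{eq:lip2}
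\end{align}
\end{lemma}

\begin{proof}
Fix all but the $i$-th function. By \eqref{eq:young}, the functional $f_i\mapsto\bestA^{-n}\T_G(\bff)$ equals $\vartheta\int f_i\bar k|k|^{p_i-2}$ for some $\vartheta\in[0,1]$ and some unit vector $k\in L^{p_i}$. By \eqref{eq:holder}, and since $D_{p_i}\le 2$,
\[\delta^*(\bff)\asymp(1-\vartheta)+D_{p_i}(f_i,k)^2.\]
The triangle inequality now gives both conclusions when $\bff$ and $\bff'$ differ only in the $i$-th function. Changing one function at a time gives \eqref{eq:lip1}. For \eqref{eq:lip2}, first use \eqref{eq:lip1} to replace $f'_{i+1},f'_{i+2}$ by $f_{i+1},f_{i+2}$.
\end{proof}

We also need the distance between normalized Gaussians $g=ce^{-q_jQ(\cdot-b)}$ and $g'=c'e^{-q_jQ'(\cdot-b')}$ on $V$. In coordinates with $Q=\sum v_a^2$ and $Q'=\sum t_av_a^2$,
\[1-\tfrac12D_{p_j}(g,g')^2=\prod_a\Big(\frac{2\sqrt{t_a}}{1+t_a}\Big)^{1/2}\exp\Big(-\frac{p_jq_jt_a(b_a-b_a')^2}{2(1+t_a)}\Big).\]
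Consequently
\begin{equation}\label{eq:gaussdist}
D_{p_j}(g,g')\asymp\min\big(1,\ \operatorname{dist}(Q,Q')+Q(b-b')^{1/2}\big).
\end{equation}

\begin{proposition}\label{prop:suff}
For every inner product and every $\xi$, one has $\delta^*(\bGamma_\xi)\le C\eps_\xi^2$.
\end{proposition}

\begin{proof}
Form the slices of $\bGamma$ using the lifts $\sigma(h_j)$. By \eqref{eq:w}, \eqref{eq:Anorm}, Lemma~\ref{lemma:coords}(iv) and \eqref{eq:gaussdist}, we have $D(\bGamma_\bh,\bGamma^V)\le C\eps\abr{\bh}^2$. This bound is trivial when $\eps\abr{\bh}>c$. Since $\bGamma^V$ is an extremizer, \eqref{eq:lip1} and \eqref{eq:moments} give
\begin{equation}\label{eq:modelslices}
\int\delta_V(\bGamma_\bh)\,d\nu_H\le C\eps^2.
\end{equation}
By \eqref{eq:split} and induction, $\delta(\bGamma)\le C\eps^2$.

For any real measurable functions $\alpha_j$,
\begin{equation}\label{eq:phasedeficit}
\delta^*\big((e^{i\alpha_j}\Gamma_j)_j\big)=\delta(\bGamma)+\tfrac12\int\big|e^{i\sum_j\alpha_j(x_j)}-1\big|^2\,d\nu.
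\end{equation}
Take $\alpha_j=\xi\circ\Phi$, and use \eqref{eq:phase2} and \eqref{eq:moments}.
\end{proof}

Theorem~\ref{thm:main}(b) follows from this proposition, \eqref{eq:lip1}, Lemma~\ref{lemma:compare}, and the invariance of $\delta$ and $D$ under symmetries.

\section{Two ingredients}

The first ingredient is the Euclidean theorem for nonnegative functions. It is a special case of \cite[Theorem 1.1]{ammari}, and is needed only for $k\le2$. A short derivation from \cite{christyoungest} is included in \S\ref{sec:final}.

\begin{theorem}[Ammari]\label{thm:euclid}
For every nonnegative normalized triple $\bff$ on $\reals^k$ there is a nonnegative normalized extremizing triple $\bg$ with $D(\bff,\bg)^2\le C(k,\bp)\,\delta(\bff)$.
\end{theorem}

The conclusions of \S\ref{sec:FE} hold outside sets whose measure is small but does not tend to zero with the deficit. The second ingredient removes these sets at no cost in the rate.

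\begin{lemma}\label{lemma:upgrade}
For each $K<\infty$ there exist $\kappa_0>0$ and $C<\infty$, depending only on $n,\bp,K$, with the following property. Let $G$ have dimension at most $n$, and let $\eps\le\eta\le\kappa_0$. Let $d_j:G\to[0,2]$ and $\E:\Lambda\to[0,\infty)$ be measurable. Suppose that for each $j$,
\[d_j(x_j)\le K\big(d_{j+1}(x_{j+1})+d_{j+2}(x_{j+2})\big)+\E(\bx)\quad\text{on }\Lambda,\]
that $\mu_j(\{d_j>\eta\})\le\kappa_0$, and that $\int\E^2\,d\nu\le\eta^2$. Then $\int d_j^2\,d\mu_j\le C\eta^2$ for each $j$.
\end{lemma}

\begin{proof}
Replace $d_j$ by $d_j\one_{d_j>\eta}$, and $\E$ by $\E+2K\eta$. Then $d_j$ vanishes outside a set of $\mu_j$--measure $\kappa_0$. Let $N=\sum_j\int d_j^2\,d\mu_j$ and $r_0=\eps^{-1/3}\in(0,\infty]$.

Use $X=\Phi(x_1)$ and $Z=\Phi(x_3^{-1})=\Phi(x_1x_2)$ as coordinates on $\Lambda$. Let $\nu_0$ be the probability measure with density proportional to
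\[\exp\big(-q_1|X|^2-q_2|Z-X|^2-q_3|Z|^2\big).\]
On $\Lambda(r_0)$ we have $\Delta(x_j)\asymp1$. There Lemma~\ref{lemma:coords}(ii) also gives $|\Phi(x_2)|^2=|Z-X|^2+O(1)$ and $|\Phi(x_3)|^2=|Z|^2+O(1)$. Thus $\nu\asymp\nu_0$ on $\Lambda(r_0)$. The complement has measure $O(\eps^2)$ for both, by \eqref{eq:moments} and \eqref{eq:global}. In the same way, $\mu_3$ and its image $\check\mu_3$ under inversion are comparable on $B_{r_0}$, and both give mass $O(\eps^2)$ to its complement.

By the discussion at the end of \S\ref{sec:slicing}, the laws of $x_1$ and $x_3$ under $\nu_0$ are $\mu_1$ and $\check\mu_3$. Moreover $d\nu_0=k\,d\mu_1\,d\check\mu_3$, where $k$ is a fixed square integrable function of $(X,Z)$. Hence
\[\int d_1^2\,d\mu_1\le C\int d_1^2\,d\nu+C\eps^2.\]
By the Cauchy--Schwarz inequality and the absolute continuity of the integral of $k^2$,
\[\int d_1d_3\,d\nu\le C\norm{k\one_{d_1\ne0}}_{2}\norm{d_1}_{L^2(\mu_1)}\norm{d_3}_{L^2(\check\mu_3)}+C\eps^2\le o_{\kappa_0}(1)N+C\eps^2.\]
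Both estimates remain valid after a cyclic permutation of the indices.

The hypothesis implies that $d_j^2\le2Kd_j(d_{j+1}+d_{j+2})+\E^2$ on $\Lambda$. Integrating and summing, we obtain $N\le o_{\kappa_0}(1)N+C\eta^2$. Since $N$ is finite, the conclusion follows for small $\kappa_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for nonnegative functions}\label{sec:nonneg}

\begin{proposition}\label{prop:nonneg}
Let $\bff$ be a nonnegative normalized triple on $G$, with deficit $\delta$. There exist an inner product on $\fg$ and a translate $\bff'$ of $\bff$ such that $\eps^2+D(\bff',\bGamma)^2\le C\delta$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. The case $G=\reals$ is Theorem~\ref{thm:euclid}. For $n\geq 2$ the group $H=G/V$ is nontrivial. We may assume that $\delta\ge0$ is small, since $D$ is bounded and $\eps$ can be made small by scaling.

Parameters are chosen in the following order. Let $K^2$ be the constant in \eqref{eq:lip2}, and let $\kappa_0$ be given by Lemma~\ref{lemma:upgrade}. Using \eqref{eq:global}, choose $r\ge2$ so that the complement of $B_r$ has $\mu_j$--measure at most $\kappa_0/2$, for every group of dimension at most $n$ and every inner product. Next choose $\kappa$ so small that \S\ref{sec:FE} applies, and that the exceptional subsets of $B_r$ produced below have total $\mu_j$--measure at most $\kappa_0/2$. All these depend only on $n,\bp$. The threshold for $\delta$ is chosen last.

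\emph{The base.} By \eqref{eq:split}, $\delta_H(\bF)\le\delta$. Apply the induction hypothesis to $\bF$, and lift the resulting translation to $G$. We may thus assume that $\fh$ has an inner product with $\eps_H^2+D(\bF,\bGamma^H)^2\le C\delta$.

Replace $f_j$ by $(\Gamma^H_j\circ\pi)\tilde f_j$. This moves $\bff$ by exactly $D(\bF,\bGamma^H)$, so it suffices to treat the new triple. By \eqref{eq:lip1} its deficit is at most $C\delta$. Now \eqref{eq:split} gives
\begin{equation}\label{eq:slicedeficit}
\int\delta_V(\bff_\bh)\,d\nu_H\le C\delta.
\end{equation}
The density of $\nu_H$ is bounded below on $\Lambda_H(100nr)$. So there is $\eta=C(r,\kappa)\delta^{1/2}$ such that $\delta_V(\bff_\bh)\le\eta^2$ on $\Lambda_H(100nr)$, outside a set of measure $\kappa$.

\emph{The functional equations.} For each $j$ and $h$, choose a normalized positive Gaussian on the fiber $\pi^{-1}(h)$ whose $D_{p_j}$--distance from $\tilde f_j$ is at most twice the infimum. This can be done in a Borel manner. Take $\tilde f_j$ itself if it is Gaussian on that fiber. Otherwise the infimum is positive, by \eqref{eq:gaussdist}, and we take the first suitable member of a fixed dense sequence, in a fixed trivialization of $\pi$. Write the chosen Gaussian as
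\[v\,s_j(h)\mapsto c\,e^{-q_jQ_{j,h}(v)}.\]
This defines Borel sections $s_j$ and forms $Q_{j,h}$.

Suppose that $\delta_V(\bff_\bh)\le\eta^2$. Form the slice using the lifts $s_j(h_j)$, so that $z=s_1(h_1)s_2(h_2)s_3(h_3)$. By Theorem~\ref{thm:euclid} the slice is within $C\eta$ of an extremizing triple, with some form $Q^*$ and centers $b_j$ of sum zero. Then the three chosen Gaussians are also within $C\eta$ of that triple. In the coordinates \eqref{eq:w} their centers are $z,0,0$, and their forms are
\[Q_{1,h_1},\qquad Q_{2,h_2}\circ A_{h_1}^{-1},\qquad Q_{3,h_3}\circ A_{h_1h_2}^{-1}.\]
By \eqref{eq:gaussdist}, each of these forms is $\approx Q^*$, which yields \eqref{eq:FEforms}. Moreover $z-b_1$, $b_2$ and $b_3$ have $Q^*$--length $O(\eta)$. Hence $Q_{1,h_1}(z)\le C\eta^2$.

\emph{The metric.} Lemma~\ref{lemma:forms}, applied with radius $50nr$, provides a form $Q$ such that $|S|\le C\eta$, and $Q_{j,h}\approx Q$ for nearly all $h\in B_{50nr}$. Give $V$ this Euclidean structure. Then \eqref{eq:FEsections} holds on nearly all of $\Lambda_H(50nr)$, and $|A_hv|\le2|v|$ on $B_1$ by \eqref{eq:Anorm}. Proposition~\ref{prop:sections} provides $\ell$ and $u_1,u_2,u_3\in V$.

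Define the inner product on $\fg$ by $|v+\ell X|^2=Q(v)+|X|^2$. The objects $\ell,\Omega,S,\sigma$ attached to it in \S\ref{sec:geometry} are those just constructed. By \eqref{eq:epsrec}, $\eps_G^2\le C\delta$.

\emph{The distance.} Apply the translation given by $(u_1,u_2,u_3)$. It preserves $\bF$, the forms $Q_{j,h}$ and the deficits of the slices, and it replaces $s_j$ by $u_j^{-1}s_ju_{j+1}$. So now $s_j\approx\sigma$ and $Q_{j,h}\approx Q$ on nearly all of $B_r$. Let
\[d_j(h)=D_{p_j}\big(\tilde f_j(\cdot\,\sigma(h)),\Gamma_j^V\big).\]
By \eqref{eq:gaussdist} and the choice of $r$ and $\kappa$, we have $d_j\le C\eta$ outside a set of $\mu_j$--measure $\kappa_0$.

Form both $\bff_\bh$ and $\bGamma_\bh$ using the lifts $\sigma(h_j)$. The distance between their $j$-th components is $d_j(h_j)$. So \eqref{eq:lip2}, for the group $V$, gives the pointwise hypothesis of Lemma~\ref{lemma:upgrade} on $\Lambda_H$, with
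\[\E(\bh)^2=K^2\big(\delta_V(\bff_\bh)+\delta_V(\bGamma_\bh)\big).\]
By \eqref{eq:slicedeficit} and \eqref{eq:modelslices}, $\int\E^2\,d\nu_H\le C\delta$. Apply that lemma to $H$, with a large multiple of $\delta^{1/2}$ as its parameter $\eta$. We conclude that
\[D_{p_j}(f_j,\Gamma_j)^2=\int_Hd_j^2\,d\mu_j\le C\delta.\qedhere\]
\end{proof}

\section{The complex-valued case}

Let $\bff$ be a normalized complex-valued triple. As before, we may assume that $\delta=\delta(\bff)$ is small. Since $\delta(|\bff|)\le\delta$, Proposition~\ref{prop:nonneg} applies to $|\bff|$. After applying a symmetry, we may assume that
\[\T_G(\bff)\ge0\quad\text{and}\quad\eps^2+D(|\bff|,\bGamma)^2\le C\delta.\]
Write $f_j=e^{i\alpha_j}|f_j|$, with $\alpha_j:G\to\torus$ Borel. The triple $(e^{i\alpha_j}\Gamma_j)_j$ is at distance $D(|\bff|,\bGamma)$ from $\bff$. By \eqref{eq:lip1} and \eqref{eq:phasedeficit},
\begin{equation}\label{eq:alphas}
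\int\big|e^{i\sum_j\alpha_j(x_j)}-1\big|^2\,d\nu\le C\delta.
\end{equation}

Choose $\kappa_0,r,\kappa$ as in \S\ref{sec:nonneg}, now with $K=1$. Consider the projection $\torus\times G\to G$ and its sections $s_j(x)=(\alpha_j(x),x)$. By \eqref{eq:alphas} and Chebyshev's inequality, these satisfy the hypothesis of Proposition~\ref{prop:sections} with $\eta=C\delta^{1/2}$.

The resulting map $\ell$ has the form $\ell X=(\xi(X),X)$ for some $\xi\in\fg^*$. Then $\Omega=d\xi$ and $\sigma(x)=(\xi(\Phi(x)),x)$. Thus $|d\xi|^2\le C\delta$. Moreover, with $\theta_j=u_j-u_{j+1}\in\torus$, the function
\[d_j=\big|e^{i\alpha_j}-e^{i(\theta_j+\xi\circ\Phi)}\big|\]
is at most $C\delta^{1/2}$ outside a set of $\mu_j$--measure $\kappa_0$.

Since $\sum_j\theta_j=0$, the pointwise hypothesis of Lemma~\ref{lemma:upgrade} holds with $K=1$ and
\[\E(\bx)=\big|e^{i\sum_j\alpha_j(x_j)}-1\big|+\big|e^{i\sum_j\xi(\Phi(x_j))}-1\big|.\]
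By \eqref{eq:alphas}, \eqref{eq:phase2} and \eqref{eq:moments}, $\int\E^2\,d\nu\le C\delta$. Therefore
\[D_{p_j}\big(e^{i\alpha_j}\Gamma_j,\,e^{i\theta_j}\Gamma_{\xi,j}\big)^2=\int d_j^2\,d\mu_j\le C\delta.\]
We have also shown that $\eps_\xi^2\le C\delta$. In view of Lemmas~\ref{lemma:scal} and \ref{lemma:compare}, this proves Theorem~\ref{thm:main}(a). \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
By Theorem~\ref{thm:main}, $\delta(\bff)=0$ if and only if $\bff$ is a Gaussian triple with $\K=0$. A left-invariant metric on a solvable Lie group is either flat or has strictly negative scalar curvature \cite[Theorem 3.1]{milnor}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nilpotent}]
A nilpotent algebra acts trivially on each $\fg_k/\fg_{k-1}$. So $R=0$, $\rho$ is trivial, and $\eps$ is the norm of the bracket. Haar measure is Lebesgue measure in exponential coordinates. It suffices to prove Lemma~\ref{lemma:compare} for the new Gaussians, with $\eps_\xi$ small.

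Let $r_0=\eps_\xi^{-1/3}$. For $|X|\le r_0$, Lemma~\ref{lemma:coords}(i) and \eqref{eq:phase1}, applied along $t\mapsto\exp tX$, give
\[\Phi(\exp X)=X+O(\eps|X|^2),\qquad \xi(\Phi(\exp X))=\xi(X)+O(\eps_\xi|X|^2).\]
So the region $|X|\le r_0$ contributes $O(\eps_\xi)$ to the distance. The connected set $\{|\Phi|<r_0/2\}$ contains $1$ and misses $\exp\{|X|=r_0\}$, so it lies inside that region. Outside the region, the $p_j$-th powers of both Gaussians therefore have mass $O(\eps_\xi^2)$. This proves the first assertion. The $L^{p_j}$ bound follows from \eqref{eq:DtoLp}.

To prove optimality, fix $j$, write $p=p_j$, and let $t>0$ be small. Start from $\bGamma$, for an inner product with $\eps^2\le t^{\max(2,p)}$. We alter $\Gamma_j$ to a unit vector $f$ with $D_p(f,\Gamma_j)^2\le Ct^{\max(2,p)}$. The new triple then has deficit $O(t^{\max(2,p)})$. It suffices to arrange that $\norm{f-g}_p\ge ct$ for every competitor $g$. Each competitor has modulus equimeasurable with a normalized Gaussian on $\reals^n$.

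If $p\le2$, round $\log\Gamma_j$ down to $t\integers$ and normalize. Under $|g|^p\,dx$, the function $\log(\norm{g}_\infty/|g|)$ has a fixed absolutely continuous distribution. So for small $t$, on a set of mass at least $1/4$, $\log|g|$ is at distance at least $t/4$ from all values of $\log f$. On that set $|f-g|\ge ct|g|$.

If $p>2$, add $t|U|^{-1/p}\one_U$ to $\Gamma_j$ and normalize, where $U$ has sufficiently small measure. Any competitor within distance $t$ of $f$ is within $3t$ of $\Gamma_j$, and hence satisfies $\norm{g}_\infty\le C\norm{\Gamma_j}_\infty$. It follows that $\norm{f-g}_{L^p(U)}\ge t/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heis}]
The coordinates $(x,t)$ are exponential coordinates, and the bracket is $(0,2\omega(x,x'))$. Apply Corollary~\ref{cor:nilpotent} to the normalized triple. The inner product has the form $|Lx|^2+a(t+\varphi(x))^2$, with $\varphi$ linear. After a shear, a dilation and a modulation in $x$, we may assume that $\varphi=0$, $a=1$ and $\xi(x,t)=bt$. These operations preserve the norms of the bracket and of $d\xi$. Thus
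\[(1+|b|)\sup_{|x|,|y|\le1}|\omega(L^{-1}x,L^{-1}y)|\le C\delta^{1/2}.\]
By \cite[Lemma 10.1]{christheis}, a consequence of the normal form of a skew matrix, this supremum equals the infimum of $\norm{(LP)^{-1}}^2$ over all symplectic matrices $P$. Composition with a suitable $P$ gives \eqref{eq:diffuse} with $\eps=C\delta^{1/2}$.
\end{proof}

\section{The Euclidean estimate}\label{sec:final}

We derive Theorem~\ref{thm:euclid} by the method of Bianchi and Egnell \cite{BE}. The input is the following theorem of Christ \cite{christyoungest}, quoted also in \cite[Theorem 7.1]{christheis}: \emph{if a sequence of normalized triples on $\reals^k$ has deficits tending to zero, then its distance in $L^{p_1}\times L^{p_2}\times L^{p_3}$ from the set of extremizing Gaussian triples tends to zero.}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let $\mathcal M$ be the manifold of nonnegative normalized extremizers, embedded in $(L^2)^3$ by $\bg\mapsto(g_j^{p_j/2})$. Its dimension is $2k+k(k+1)/2$. If the theorem fails, there is a sequence of triples $\bff$, at distances $t>0$ from $\mathcal M$, with $\delta/t^2\to0$. By Christ's theorem and \eqref{eq:pointwise}, $t\to0$. By \eqref{eq:gaussdist} the distance is eventually attained. After an affine change of variables we may assume that it is attained at $\bGamma$.

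Let $\expect$ denote integration against $\nu$, and write
\[f_j=(1+u_j)\Gamma_j,\qquad (1+u_j)^{p_j/2}=1+tw_j.\]
Then $\sum_j\expect w_j^2=1$, and $2\expect w_j=-t\,\expect w_j^2\to0$. The triple $(w_j\Gamma_j^{p_j/2})$ is orthogonal to $\mathcal M$ at $\bGamma$. Pass to a subsequence along which $\frac2{p_j}w_j$ converges weakly in $L^2(\mu_j)$, to $a_j$. With $b_j(u)=((1+u)^{p_j}-1-p_ju)/p_j$, normalization gives $-\expect u_j=\expect b_j(u_j)$. Hence
\begin{equation}\label{eq:expansion}
\delta=\sum_j\expect b_j(u_j)-\sum_{i<j}\expect u_iu_j-\expect u_1u_2u_3.
\end{equation}

By \eqref{eq:pointwise}, $b_j(u_j)\asymp t^2w_j^2$. Let $u_j'=u_j\one_{tw_j\le1}$ if $p_j<2$, and $u_j'=u_j$ otherwise, so that $|u_j'|\le Ct|w_j|$. Both of the functions
\[t^{-1}u_j'\qquad\text{and}\qquad t^{-1}\operatorname{sgn}(u_j)\big(2b_j(u_j)/(p_j-1)\big)^{1/2}\]
are bounded in $L^2$, and differ from $\frac2{p_j}w_j$ by terms tending to zero in measure. So both converge weakly to $a_j$. Therefore $\liminf t^{-2}\expect b_j(u_j)\ge\frac12(p_j-1)\expect a_j^2$. Also $t^{-2}\expect u_i'u_j'\to\expect a_ia_j$ for $i\ne j$, because this bilinear form is Hilbert--Schmidt.

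In $L^{p_j}(\mu_j)$, the function $u_j$ has norm $O(t^{\min(1,2/p_j)})$ by \eqref{eq:DtoLp}, and $u_j-u_j'$ has norm $O(t^{2/p_j})$. Inequality \eqref{eq:euclid} says that $\expect\prod_j|\phi_j(x_j)|\le\prod_j\norm{\phi_j}_{L^{p_j}(\mu_j)}$. At most one $p_j$ is $\ge2$, and $p_i^{-1}+p_j^{-1}>1$ for $i\ne j$. It follows that $\expect|u_1u_2u_3|$ and $\expect|(u_i-u_i')u_j|$ are $o(t^2)$. So \eqref{eq:expansion} yields
\[0\ge\mathcal Q(a):=\sum_j(p_j-1)\expect a_j^2-\sum_{i\ne j}\expect a_ia_j.\]

Expand $\sqrt{p_j-1}\,a_j$ in the orthonormal Hermite polynomials for $\mu_j$, with coefficients $y_{j,\alpha}$. Only $|\alpha|\ge1$ occurs. By Mehler's formula and \eqref{eq:corr}, with $r_{jj}=1$,
\[\mathcal Q(a)=\sum_{|\alpha|\ge1}\sum_{i,j}r_{ij}^{|\alpha|-1}y_{i,\alpha}y_{j,\alpha}.\]
Now $(r_{ij})$ is the Gram matrix of three pairwise nonparallel unit vectors in a plane, and $(r_{ij}^{l})$ is the Gram matrix of their $l$-th tensor powers. The latter has rank $1$ for $l=0$, rank $2$ for $l=1$, and rank $3$ for $l\ge2$. Thus $\mathcal Q\ge0$, and its kernel has dimension $2k+k(k+1)/2$.

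By \eqref{eq:expansion}, the logarithmic derivative at $\bGamma$ of any curve in $\mathcal M$ lies in this kernel. Counting dimensions, these derivatives exhaust it. So the weak limit of $(w_j\Gamma_j^{p_j/2})$ is both tangent and orthogonal to $\mathcal M$, and $a=0$. But then \eqref{eq:expansion} gives
\[t^{-2}\delta=t^{-2}\sum_j\expect b_j(u_j)+o(1)\ge c+o(1),\]
a contradiction.
\end{proof}

\end{document}
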